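\documentclass[11pt]{amsart}
\usepackage{amssymb,euscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\iso}{\cong}
\newcommand{\Cat}{\EuScript{C}}
\newcommand{\E}{\EuScript{E}}
\renewcommand{\O}{\EuScript{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Exact Lagrangian submanifolds in plumbings]{Exact Lagrangian submanifolds in plumbings of $T^*\!S^n$ \\ and deformed preprojective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A closed exact Lagrangian submanifold of a cotangent bundle is now known to have the homotopy type of the base. Much less is known once several cotangent bundles are plumbed together. Dehn twists then produce Lagrangians of unbounded complexity, and the quiver governing the Fukaya category is usually wild, so that its objects cannot be listed. In this paper we determine the homology of Lagrangian submanifolds without such a list. We deform the category until few spherical objects are left, and then count dimensions in varieties of modules.

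Fix $n\geq 4$ and an arbitrary finite tree with vertex set $I$. Let $M$ be the plumbing of copies of $T^*\!S^n$ along this tree. The zero-sections $Z_i$, $i\in I$, form a basis of $H_n(M;\Z)$.

\begin{theorem}\label{th:main}
Let $L\subset M$ be a closed connected exact Lagrangian submanifold.
\begin{enumerate}
\item\label{item:mod2} $H^j(L;\Z/2)=0$ for $1<j<n-1$, and the Maslov class of $L$ is divisible by $n-2$.
\item\label{item:integral} If the Maslov class vanishes, $L$ has the integral cohomology of a connected sum of $g\geq0$ copies of $S^1\times S^{n-1}$.
\end{enumerate}
Suppose that $H^1(L;\Z)=0$, so that $L$ is an integral homology sphere by \eqref{item:integral}. Then
\begin{enumerate}\setcounter{enumi}{2}
\item\label{item:class} $[L]\in H_n(M;\Z)$ is primitive;
\item\label{item:group} every finite-dimensional complex representation of $\pi_1(L)$ is trivial, so $L$ is a homotopy sphere if $\pi_1(L)$ is residually finite;
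\item\label{item:pair} $L$ meets every closed connected Lagrangian $L'$ with $H^1(L';\Z)=0$ and $[L']\equiv[L]$ mod $2$.
\end{enumerate}
\end{theorem}

When the tree is a point, this contains Seidel's theorem on $T^*\!S^n$ \cite{seidel04} for $n\geq4$, with integer coefficients and without the hypothesis $w_2(L)=0$. In that case more is known: $L$ is always a homotopy sphere \cite{abouzaid,kragh}, and its smooth structure is constrained \cite{aack,porcelli-smith}. For the tree $A_2$, Abouzaid and Smith \cite{abouzaid-smith} showed that exact Lagrangians of Maslov class zero are homotopy spheres in primitive classes. For $A_m$, Seidel \cite{seidel12} proved \eqref{item:class} and \eqref{item:pair} for Lagrangians which are assumed to be spin rational homology spheres. In the dimensions that we exclude, there are Ritter's theorem for Dynkin trees and $n=2$ \cite{ritter}, and the restrictions on three-manifolds obtained from dilations in \cite{ganatra-pomerleano}. Exact copies of $S^1\times S^{n-1}$ occur in all non-simple Milnor fibres \cite{keating}, so one should not expect only spheres.

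Our main concern is with odd $n$, although the proof covers both parities. For odd $n$ the intersection form of $M$ says nothing about the Betti numbers of $L$. Moreover, the classes in $H^n(M)$ have odd degree, so away from characteristic two they do not deform the Fukaya category. We get around this by forgetting even the parity of its objects. In odd dimensions, parts \eqref{item:mod2}, \eqref{item:integral} and \eqref{item:group} for general trees appear to be new. Parts \eqref{item:class} and \eqref{item:pair} then follow by the method of \cite{seidel12}.

The natural complete statement would be that every $L$ is homotopy equivalent to a connected sum of sphere bundles over the circle. We do not prove this. Odd torsion is not excluded when the Maslov class is nonzero, and our dimension counts see $\pi_1(L)$ only through its finite-dimensional representations.

\section{Ungraded matrix factorizations}

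Throughout, $k$ is an uncountable algebraically closed field, and $N=n-2$. The zigzag algebra $A$ of the tree has a basis consisting of idempotents $e_i$ of length $0$, elements $a_{ij}\in e_iAe_j$ of length $1$ for adjacent $i,j$, and elements $w_i\in e_iAe_i$ of length $2$. The only nonzero products of basis elements of positive length are $a_{ij}a_{ji}=w_i$. The sum of the coefficients of the $w_i$ is a nondegenerate symmetric trace on $A$. It induces a trace $\tr$ on the endomorphisms of any finitely generated projective module. Choose signs $\eta_i=\pm1$ which are opposite on adjacent vertices. For $\lambda\in k^I$, let $w_\lambda$ be the central element $\sum\eta_i\lambda_iw_i$.

An object of the category $\Cat^\lambda$ is a pair $E=(P,D)$, where $P$ is a finitely generated projective right $A$-module and $D\in\End_A(P)$ satisfies $D^2=w_\lambda$. No grading of $P$ is required. The morphism complex is $\Z/2$-graded, with $\Hom_A(P,P')$ in both degrees. Its differential is $D'f-fD$ for even $f$ and $D'f+fD$ for odd $f$. We write $\Hom(E,E')$ for its even cohomology. The shift of $E$ is $(P,-D)$, and cones are defined as usual.

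Write $P=\bigoplus W_i\otimes e_iA$ and decompose $D=d+x+t$ by length. The equation for $D$ becomes
\begin{equation}\label{eq:components}
 d^2=0,\qquad dx+xd=0,\qquad d_it_i+t_id_i+\textstyle\sum_jx_{ij}x_{ji}=\eta_i\lambda_i.
\end{equation}
Thus $H(E)=H(W,d)$ is a module over the deformed preprojective algebra $\Pi^\lambda$, whose relations are $\sum_jx_{ij}x_{ji}=\eta_i\lambda_i$. All modules will be finite-dimensional.

Let $P'\subset P$ be generated by a complement of $\ker d$. Then $P'\oplus DP'$ is a contractible subobject, and the quotient is \emph{minimal}, meaning that it has $d=0$. It follows that a morphism is invertible if it is bijective on $H$. It also follows that isomorphic minimal objects are conjugate, and that $\tr D$ is an isomorphism invariant. A minimal object is a pair $(X,t)$, where $X$ is a $\Pi^\lambda$-module and $t=(t_i)$ is arbitrary.

Let $(\cdot,\cdot)$ be the form on $\Z^I$ given by the Cartan matrix of the tree, and put $q(m)=(m,m)/2$. We apply both to modules through their dimension vectors. For modules $X,X'$, the supercommutator with $x$ makes $\Hom_A(P,P')$ into a complex graded by length. Its cohomology groups are $\Hom(X,X')$, $\Ext^1(X,X')$ and, by the trace pairing, $\Hom(X',X)^\vee$. Multiplication by $\eta$ shows that the opposite sign convention gives the same groups. Using lower case for dimensions, we get
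\begin{equation}\label{eq:euler}
 \hom(X,X')-\ext^1(X,X')+\hom(X',X)=(X,X').
\end{equation}

\begin{lemma}\label{th:minimal}
\begin{enumerate}
\item\label{item:filtration} $\Hom((X,t),(X',t'))$ has a filtration with quotients $\ker\delta_-$, $\Ext^1(X,X')$ and $\operatorname{coker}\delta_+$. Here $\delta_\pm:\Hom(X,X')\to\Hom(X',X)^\vee$ is induced by $f\mapsto t'f\pm ft$.
\item\label{item:functional} The isomorphism class of $(X,t)$ depends only on $X$ and the functional $f\mapsto\tr(tf)$ on $\End(X)$.
\end{enumerate}
\end{lemma}

\proof For the first part, filter by length. For the second, conjugation by $1+h$, with $h$ of length one, adds $hx-xh$ to $t$. These elements form the annihilator of $\End(X)$. \qed

A module $X$ is a \emph{brick} if $\End(X)=k$, and \emph{rigid} if $\Ext^1(X,X)=0$. Let $S$ be a rigid simple module, and $(P_S,x_S)$ the object $(S,0)$. Give $U=\Hom_A(P_S,P)$ the differential $\partial f=(Df-fx_S)\eta$, where $\eta$ acts on the multiplicity spaces of $P_S$. Its cohomology is $\Hom((S,0),E)$. Define $T_SE$ to be the cone of the evaluation map
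\[
 (U\otimes P_S,\ \partial\otimes\eta+1\otimes x_S)\longrightarrow E,
\]
and define $T_S^{-1}$ dually. Replacing $P$ by $P\oplus P$ turns our objects into ordinary $\Z/2$-graded factorizations, and these constructions into the usual twists along a spherical object. The natural transformations comparing their composites with the identity are given by the usual formulas. They are invertible because this can be tested on $H$. So $T_S^{\pm1}$ are mutually inverse quasi-equivalences, and they preserve $\tr D$.

A \emph{length grading} of $E$ is a $\Z$-grading of $P$, compatible with length in $A$, for which $D$ has degree one. Every $(X,0)$ has one. The twists act on length-graded objects and preserve their graded morphism spaces.

\begin{lemma}\label{th:twist}
For $E=(X,t)$,
\begin{align*}
 \dim H(T_SE)&=\dim X+\big(2\hom(X,S)-(S,X)\big)\dim S,\\
 \dim H(T_S^{-1}E)&=\dim X+\big(2\hom(S,X)-(S,X)\big)\dim S.
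\end{align*}
\end{lemma}

\proof Apply Lemma \ref{th:minimal} to $\Hom((S,0),E)$, and let $\rho$ be the rank of $\delta_+=\delta_-$. Then $\dim H(U)=\hom(S,X)+\ext^1(S,X)+\hom(X,S)-2\rho$. Since $S$ is simple, the image of $H(U)\otimes S\to X$ consists of $\hom(S,X)-\rho$ copies of $S$. The first formula now follows from \eqref{eq:euler}, and the second is dual. \qed

We call $E$ \emph{reduced} if no $T_S^{\pm1}$ lowers $\dim H(E)$. By the lemma, this means that
\begin{equation}\label{eq:reduced}
 \hom(S,X),\ \hom(X,S)\ \geq\ (S,X)/2\qquad\text{for all rigid simple $S$.}
\end{equation}

Finally, let $\O$ be a complete Noetherian local $k$-algebra which is a domain, with residue field $k$. Deform $D$ to a solution of $D^2=w_\lambda$ over $\O$, and pass to the algebraic closure of the fraction field. We call the result a \emph{generization} of $E$. For example, the generic point of any irreducible variety of solutions through $D$ gives one. Deformations are Maurer--Cartan elements in the endomorphism dg algebra, so up to conjugation they are invariant under quasi-isomorphism. In particular, generization is compatible with isomorphisms and with twists.

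{\em References.} The algebras $\Pi^\lambda$ are due to Crawley-Boevey and Holland \cite{cbh}. Spherical twists are from \cite{seidel-thomas}. Lemma \ref{th:minimal}, and the idea of shortening cohomology by twists, are modelled on \cite{ishii-uehara}. For Maurer--Cartan theory see \cite{goldman-millson}.

\section{Deformed preprojective algebras}

Taking traces shows that the dimension vector $m$ of a $\Pi^\lambda$-module satisfies $\lambda\cdot m=0$. We call $\lambda$ \emph{admissible} if the solutions $m\in\Z^I$ of this equation span a subspace of $k^I$ of dimension at most one. Since $k$ is uncountable, every linear hyperplane in $k^I$ contains admissible points. In this section $\lambda$ is admissible.

\begin{prop}\label{th:brick}
Let $(X,t)$ be a nonzero reduced object, all of whose generizations are indecomposable. Then it has a generization $(X',t)$ such that either $X'$ is a brick, or $(X',t)$ is not reduced. In characteristic two, the first alternative holds.
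\end{prop}

The proof compares a lower and an upper bound for the dimension of a family of modules. We begin with a consequence of admissibility.

\begin{lemma}\label{th:rigid}
Non-isomorphic rigid simple modules satisfy $\ext^1(S,S')\geq2$.
\end{lemma}

\proof Their dimension vectors $\beta,\beta'$ have Gram determinant $4-\ext^1(S,S')^2$. In characteristic zero this vanishes. In characteristic $p$, the vector $\beta$ is nonzero mod $p$ because $q(\beta)=1$, so $\beta'=a\beta+p\beta''$ with $a\in\Z$ and $\beta''\in\Z^I$. The determinant is then $p^2$ times that of $\beta,\beta''$, which is $0$ or $3$ mod $4$ because the form is even. Neither $3$ nor $4$ can be written in this way. \qed

Let $\Rep(m)$ be the variety of module structures on $\bigoplus k^{m_i}$. For an irreducible closed subset $Y$ which is invariant under change of basis, put
\[
 \kappa(Y)=\dim Y-\textstyle\sum m_i^2+q(m).
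\]

\begin{lemma}\label{th:lower}
For $m\neq0$, every component of $\Rep(m)$ has $\kappa\geq1-q(m)$. Suppose moreover that $X\in\Rep(m)$ satisfies \eqref{eq:reduced}, that $S$ is rigid simple of dimension $\beta$ with $c=(\beta,m)/2>0$, and that $m\notin\Z\beta$. Then $X$ lies in some $Y$ with
\[
 \kappa(Y)\geq\tfrac34-q(m-c\beta),
\]
on which $\hom(S,-)\geq\lfloor c\rfloor$ and $\hom(-,S)\geq\lceil c\rceil$.
\end{lemma}

\proof The $\sum m_i^2$ equations defining $\Rep(m)$ satisfy one linear relation, given by the signed sum of traces. This proves the first claim.

If $\lambda_j\neq0$, the reflection functor at $j$ is a Morita equivalence to another deformed preprojective algebra, acting on dimension vectors by the simple reflection \cite[Theorem 5.1]{cbh}. It identifies the moduli stacks of modules and preserves $q$, hence also $\kappa$. Since $q(\beta)>0$, the vector $\beta$ pairs positively with some vertex $j$. If $\lambda_j=0$, then $S$ is the one-dimensional module at $j$, by \eqref{eq:euler}. Otherwise, reflection lowers $\dim S$. So we may assume that $S$ is the one-dimensional module at a vertex $i$ with $\lambda_i=0$.

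The equation at $i$ says that $W_i\to\bigoplus_{j\sim i}W_j\to W_i$ is a complex. The middle term has dimension $r_1+r_2$, where $r_1=m_i-\lfloor c\rfloor$ and $r_2=m_i-\lceil c\rceil$. Consider the complexes whose two maps have ranks at most $r_1$ and $r_2$. By \eqref{eq:reduced}, they include the one given by $X$. Choosing an $r_1$-dimensional subspace between the image and the kernel shows that they form an irreducible variety of dimension $r_1r_2+m_i(r_1+r_2)$. This exceeds the naive count $2m_i(r_1+r_2)-m_i^2$ by $\lfloor c\rfloor\lceil c\rceil\geq c^2-\frac14$. Now impose the equations at the other vertices, which still satisfy one relation. Any component through $X$ has $\kappa\geq\frac34+c^2-q(m)=\frac34-q(m-c\beta)$. \qed

\begin{lemma}\label{th:upper}
Let the geometric generic point of $Y$ have distinct composition factors $S_s$, with multiplicities $n_s$. Put $p_s=1-q(S_s)=\frac12\ext^1(S_s,S_s)$. Then $\kappa(Y)\leq\sum n_sp_s$. If there is only one $S_s$ and $p_s=1$, then $\kappa(Y)\leq1$, with equality only if the generic module is uniserial.
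\end{lemma}

\proof For a module $X$ over an extension field, let $\kappa(X)$ refer to the closure over $k$ of its orbit. Extensions $0\to X_1\to X\to X_2\to0$ with fixed ends form a stack of dimension $\ext^1(X_2,X_1)-\hom(X_2,X_1)$. By \eqref{eq:euler}, this gives
\begin{equation}\label{eq:subadditive}
 \kappa(X)\leq\kappa(X_1)+\kappa(X_2)+\hom(X_1,X_2).
\end{equation}
Choose a simple quotient $S$ of $X$, and let $X_2$ be the largest quotient all of whose composition factors are $S$. Then $\Hom(X_1,X_2)=0$. By induction, it suffices to show that $\kappa(X_2)\leq p=1-q(S)$.

If $p=0$, then $X_2$ is a direct sum of copies of $S$, and $\kappa(X_2)=0$. Otherwise let its radical layers be $S^{b_1},\dots,S^{b_l}$. For fixed $S$ we have $\kappa(S^b)=-pb^2$, and $S$ depends on at most $2p$ parameters. Applying \eqref{eq:subadditive} to the radical filtration with $S$ fixed, and then letting $S$ vary, we find
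\[
 \kappa(X_2)\leq2p-p\sum b_j^2+\sum b_jb_{j+1}\leq2p-1-(p-1)\sum b_j^2\leq p.
\]
The middle inequality is strict unless all $b_j=1$. \qed

\proof[Proof of Proposition \ref{th:brick}]
Let $m$ be the dimension vector of $X$. Call a rigid simple module $S$ \emph{special} if $(S,m)>0$. Such an $S$ is a composition factor of every module of dimension $m$. There is at most one: by Lemma \ref{th:rigid}, each of two special modules would have larger multiplicity than the other. If $m$ is a multiple of the dimension vector $\beta$ of a special $S$, then $X=S^b$, as one sees by reflecting $S$ to a vertex. By Lemma \ref{th:minimal}, $t$ then amounts to a $b\times b$ matrix. A generic matrix is diagonalizable, so $b=1$ and we are done.

In all other cases, let $Y$ be the set provided by Lemma \ref{th:lower} if there is a special module, and put $\bar m=m-c\beta$. If there is none, let $Y$ be a component of $\Rep(m)$ through $X$, and put $\bar m=m$. Let $X'$ be the geometric generic point of $Y$. We may assume that $(X',t)$ is reduced. In characteristic two this is automatic, since admissibility makes $c$ an integer.

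By Lemma \ref{th:minimal}\eqref{item:functional}, $X'$ is not the sum of two nonzero modules without a common composition factor. Hence its composition factors $S_s$ form a connected graph, if we join $s\neq s'$ whenever $e_{ss'}=\ext^1(S_s,S_{s'})=-(S_s,S_{s'})$ is nonzero.

Write $\bar m=\sum\bar n_s[S_s]$. Here $\bar n_s=n_s$, except that $\bar n_s=n_s-c$ for the special module. All $\bar n_s$ are at least $1$. Indeed, if $c>n_s-1$, then by \eqref{eq:reduced} the module $S^{n_s}$ is both a submodule and a quotient of $X'$. It then splits off, contrary to the previous paragraph. Lemmas \ref{th:lower} and \ref{th:upper} give
\begin{equation}\label{eq:count}
 \sum_su_s\geq\tfrac34,\qquad\text{where }u_s=\bar n_s\big(p_s+\tfrac12(\bar m,S_s)\big).
\end{equation}

If $S_s$ is rigid, then $u_s\leq0$. This is clear if there is no special module, or if $S_s$ is special. If another factor $S_{s'}$ is special, then $(\bar m,S_{s'})=0$ and Lemma \ref{th:rigid} give $\bar n_{s'}\geq\bar n_s$. Hence $(\bar m,S_s)\leq2\bar n_s-2\bar n_{s'}\leq0$. If $S_s$ is not rigid, then
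\[
 u_s=n_s\big(1-(n_s-1)(p_s-1)-\tfrac12v_s\big),\qquad v_s=\sum_{s'\neq s}\bar n_{s'}e_{ss'}.
\]

Suppose that there are at least two distinct factors, and choose $s$ with $u_s>0$. Then $0<v_s<2$, so $s$ has a unique neighbour $s'$, and $e_{ss'}=1$. The Gram matrix of the factors has rank at most one over $k$. It follows first that $(S_s,S_s)\neq0$. So $p_s\geq2$, which forces $n_s=1$ and $u_s\leq\frac12$. It follows also that the rows other than $s,s'$ vanish in $k$, because their entries in column $s$ do. Those rows contain no entry $-1$, so they contribute nothing positive to \eqref{eq:count}. Therefore $u_{s'}>0$, and the same reasoning applies to $s'$. Thus $X'$ is a nonsplit extension of two distinct simple modules, which is a brick.

If there is only one factor $S_s$, then \eqref{eq:count} gives $n_s=1$ or $p_s=1$. It remains to exclude $p_s=1$, $n_s\geq2$. In that case $Y$ is a component with $\kappa(Y)=1$, and $X'$ is uniserial. Let $m'$ be the dimension vector of its maximal submodule, and $m''=m-m'$. The form vanishes on the span of $m',m''$. Block triangular module structures are obtained from points of $\Rep(m')\times\Rep(m'')$ by choosing off-diagonal blocks subject to $\sum m_i'm_i''$ equations. So by Lemma \ref{th:lower}, the variety of modules equipped with a submodule of dimension $m'$ has dimension at least $\sum m_i^2+2$ at every point. Its map to $\Rep(m)$ is finite near $X'$. Hence $X'$ lies on a component with $\kappa\geq2$, which is impossible for the generic point of $Y$. \qed

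{\em References.} Estimates of this kind are due to Crawley-Boevey \cite{cb01,cb03}. In particular, Lemma \ref{th:upper} is a variant of his count of modules by top-type.

\section{The Fukaya category}

In this section $L$ has Maslov class zero, and is spin unless $\operatorname{char}k=2$. We fix a grading and, where needed, a spin structure. Each local system $\xi$ of finite rank then makes $L$ into an object of the Fukaya category. Since $n\geq3$, every such object is isomorphic to a twisted complex built from the $Z_i$ \cite{abouzaid-smith}; see also \cite{jkl}.

For suitable gradings, the Floer cohomology algebra of the $Z_i$ is $A$, where $a_{ij}$ has \emph{degree} $1$ if $\eta_i=1$ and degree $n-1$ otherwise. An element of $e_iAe_j$ of length $l$ has degree $nl/2+(\eta_j-\eta_i)N/4$. An $A_\infty$-product with $r>2$ inputs must therefore lower total length by $2(r-2)/n$. On inputs of positive length it would have to lower it by at least $r-2$. So a strictly unital minimal model has no higher products.

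Thus $(L,\xi)$ is represented by a \emph{graded} object $E(\xi)=(P,D)$ of $\Cat^0$, by which we mean that $P$ is graded by degree and $D$ has degree one. Graded objects have the usual groups $\Ext^j$, computed with the differential $D'f-(-1)^jfD$, and
\begin{equation}\label{eq:floer}
 \Ext^*(E(\xi),E(\xi'))\iso H^*(L;\xi^\vee\otimes\xi').
\end{equation}
The cohomology of $(W_i,d)$ is the Floer cohomology of $(L,\xi)$ with a cotangent fibre of $Z_i$.

By \eqref{eq:floer}, the functor $\xi\mapsto E(\xi)$ is fully faithful and its image is closed under extensions. Hence the graded deformations of $E(\xi)$ over Artinian rings, and in the limit over complete local rings, come from deformations of $\xi$. Floer complexes depend algebraically on the monodromy. So in an algebraic family of graded objects, those isomorphic to $E(\xi)$ for some irreducible $\xi$ of given rank form a constructible set. This set is closed under generization, and is therefore open.

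We apply this to the action of $c\in k^*$ on $\Cat^\lambda$ given by
\[
 \gamma_c(d+x+t)=cd+x+c^{-1}t.
\]
If $\xi$ is irreducible, then for all but finitely many $c$, the object $\gamma_cE(\xi)$ again comes from an irreducible local system. Note also that conjugation by $\eta$ identifies $\gamma_{-1}(P,D)$ with $(P,-D)$.

Give the $a_{ij}$ of degree $1$ \emph{weight} $0$ and the others weight $1$, so that length equals degree minus $N$ times weight. A weight grading of a graded object is a compatible second $\Z$-grading of $P$ which is preserved by $D$. Call an irreducible $\xi$ \emph{regular} if $E(\xi)$ has a weight grading for which $H^*(L;\End\xi)$ lies in degrees $0,1$ with weight $0$, and in degrees $n-1,n$ with weight $1$. A generization of $\xi$ means a local system, over an algebraically closed extension of $k$, which specializes to $\xi$ in the representation variety.

\begin{prop}\label{th:regular}
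Every irreducible local system has a regular generization.
\end{prop}

To prove this, we move $E(\xi)$ into $\Cat^\lambda$. A \emph{lift} of $\xi$ is an object $(P,D')$ of $\Cat^\lambda$ with $P$ graded and
\[
 D'=D+(\text{terms of degree}\geq2),\qquad(P,D)\iso E(\xi).
\]
The cancellation described after \eqref{eq:components}, applied to a homogeneous complement of the kernel of the leading differential, allows us to assume that $(P,D)$ is minimal.

\begin{lemma}\label{th:lift}
Let $\xi$ be irreducible.
\begin{enumerate}
\item For some admissible $\lambda$, it has a lift with $\tr D'=0$.
\item Every lift is nonzero and indecomposable. Each generization of a lift is isomorphic to a lift of a generization of $\xi$.
\end{enumerate}
\end{lemma}

\proof Let $\E$ be the endomorphism dg algebra of $E=E(\xi)$ in $\Cat^0$. It is graded both by parity and by degree. The part where the two agree mod $2$ computes $\Ext^*(E,E)$. The other part computes
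\[
 \Ext^*(\gamma_{-1}E,E)\iso\Ext^*(\gamma_{-c}E,\gamma_cE).
\]
For general $c$, both objects on the right come from irreducible local systems. By \eqref{eq:floer} and Poincar\'e duality, $H(\E)$ lies in degrees $0,\dots,n$, and its even part in degree $n$ has dimension at most one. In degree zero it is spanned by the identity and possibly an odd isomorphism $\theta$.

The classes $[w_\lambda]$ are even of degree $n$, so they vanish for all $\lambda$ in some hyperplane. Choose an admissible $\lambda$ there. We must solve $\partial b+b^2=w_\lambda$ with $b$ odd. Start with an element of degree $n-1$ whose differential is $w_\lambda$. The error has degree $2n-2>n$. The lowest term of the error is always closed, because $w_\lambda$ is central, so it is exact and can be removed. This process ends, and gives $D'=D+b$ with all terms of degree $1$ mod $N$. Only terms of degree $n$ can contribute to the trace. Since $N\geq2$ there are none, so $\tr D'=0$.

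For the second part, let $\E_0$ be $k$ or $k\oplus k\theta$, according to whether $\theta$ exists. We can arrange that $\theta^2=1$ on the chain level. In characteristic two, take the identity map regarded as odd. Otherwise $\theta^2$ is a nonzero scalar plus a nilpotent, by minimality, and we divide $\theta$ by a square root which is a polynomial in $\theta^2$. Choose a parity-graded $\E_0$-bimodule complement $C$ to the coboundaries in degree one. This is possible by semisimplicity or, in characteristic two, by using the same complement in both parities. Then
\[
 \E'=\E_0\oplus C\oplus\E^{\geq2}
\]
is a quasi-isomorphic dg subalgebra of $\E$. Filtering by degree shows that it remains one for the differential given by any lift $D'$.

The part of $\E'$ of positive degree is a nilpotent dg ideal. So the endomorphism ring of a lift is local, with residue field $k$. Next, any deformation of a lift is conjugate to one given by a Maurer--Cartan element $a\theta+b_1+b_2+\cdots$ of $\E'$, with coefficients in the maximal ideal of $\O$. The degree zero part of the equation is $a^2=0$, so $a=0$. The degree two part then says that $(D+b_1)^2=0$. This is a graded deformation of $E(\xi)$, so it comes from a deformation of $\xi$. \qed

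\proof[Proof of Proposition \ref{th:regular}]
Fix $\lambda$ as in Lemma \ref{th:lift}. Consider all lifts $E'$ of trace zero of generizations of $\xi$, and all composites $\Psi$ of twists and their inverses. Choose these so that $\dim H(\Psi E')$ is as small as possible. Proposition \ref{th:brick} applies to $\Psi E'$, and our choice rules out its second alternative. After one more generization, $\Psi E'\iso(X,t)$ with $X$ a brick. Since $\tr t=0$, Lemma \ref{th:minimal} gives $\Psi E'\iso(X,0)$. In particular, $E'$ is isomorphic to a length-graded object, so $\gamma_cE'\iso E'$ for every $c$. We rename the field and the local system, so that $E'=(P,D')$ is a lift of $\xi$, with minimal leading term $E=(P,D)$.

For general $c$, the morphism complexes between $E$ and $\gamma_cE$ have no cohomology in negative degrees. An isomorphism $E'\to\gamma_cE'$ and its inverse can therefore be represented by maps with all terms of degree $\geq0$. The degree zero term of the isomorphism is nonzero in cohomology, since otherwise the identity of $E'$ would be nilpotent. By Schur's lemma and minimality, it is bijective. So $D'$ and $\gamma_cD'$ are conjugate under the group $G$ of $A$-linear automorphisms of $P$ with all terms of degree $\geq0$.

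Let $k^*$ act on $P=\bigoplus W_i\otimes e_iA$ by length. Consider the algebraic subgroup of $G\rtimes k^*$ consisting of those $(g,c)$ which conjugate $D'$ to $cD'$. We have shown that it surjects onto $k^*$, so it has a cocharacter with nontrivial image there. After conjugating $D'$ by an element $1+(\text{terms of positive degree})$, we may assume that this cocharacter preserves degree. It defines a second grading $l$ of $P$, with rational values, compatible with length in $A$, for which $D'$ has $l=1$. Write $j$ for degree. The class of $j-l$ mod $N$ is preserved by $A$ and $D$, so it is constant because $E$ is indecomposable. After shifting $l$, the function $(j-l)/N$ is a weight grading of $E$, and $l$ is a length grading of $E'$.

Now $\Psi E'$ is length-graded. Its cohomology is a brick, and so lies in a single value of $l$. Hence the $l$-graded endomorphisms of $E'$ have dimensions $1,\ext^1(X,X),1$ for $l=0,1,2$, and vanish otherwise.

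Filtering by $j$ gives a spectral sequence from $\Ext^*(E,E)$ to these groups. The change from signs $(-1)^j$ to signs $(-1)^l$ does not affect its first page, since $(P,D)\iso(P,-D)$ as bigraded objects. The terms of $D'-D$ have $j\equiv1$ mod $N$, so the differentials raise $j$ by at least $n-1$. They can therefore only leave $\Ext^0$ or enter $\Ext^n$. The identity survives, and so does the class dual to it under the trace pairing. Hence the spectral sequence degenerates. These two classes have $(j,l)=(0,0)$ and $(n,2)$. All others have $l=1$ and $0<j<n$, so $j=1$ or $j=n-1$. Thus $\xi$ is regular. \qed

{\em References.} Foundations for the Fukaya category are in \cite{seidel08}. The use of a second grading on Lagrangian objects is due to Seidel \cite{seidel12}, who obtains it from the vanishing of $H^1$.

\section{Microsheaves}

If the Maslov class is nonzero, there is no filtration by degree to control a lift. In characteristic two we can construct the deformation geometrically instead. This section is used only for Theorem \ref{th:main}\eqref{item:mod2}.

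Let $\operatorname{char}k=2$. Consider the commutative dg algebras $R=k[u^{\pm1}]\subset R_1=k[v^{\pm1}]$, with zero differential, where $\deg v=-1$ and $u=v^N$. Give $M$ the usual Liouville structure whose core is $\bigcup Z_i$. We use the following results of Nadler and Shende \cite[Theorems 1.1 and 1.3, and the specialization functor preceding the latter]{nadler-shende}.

\begin{theorem}\label{th:ns}
A Maslov datum on $M$ with coefficients in $R$ determines $R$-linear sheaves of categories of microsheaves. Such data form a torsor over maps $M\to B\Pic(R)$. Microsheaves on a closed exact Lagrangian $L$ are local systems of $R$-modules, twisted by the difference between the given datum and that of $T^*\!L$. There is an exact fully faithful $R$-linear functor $\psi$ from microsheaves on $L$ to microsheaves on the core. \qed
\end{theorem}

The functor $\psi$ preserves finiteness of microstalks. Indeed, it is defined by representing microsheaves as sheaves, moving these by a contact isotopy, and taking nearby cycles. By noncharacteristic propagation, a stalk of the limit is the complex of sections, over a small ball, of a single member of the isotopy. That complex is perfect when the local system has finite rank.

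Start with the Maslov datum over $\Z/2$ given by the grading of $M$. Since $M$ is homotopy equivalent to a wedge of $n$-spheres, we can change this datum by the map whose restriction to $Z_i$ is
\[
 \lambda_iu\in\pi_{n-2}R=\pi_nB\Pic(R).
\]
This map lifts to the $(n-1)$-connected cover of $B\Pic(R)$. So its restriction to $L$ is null-homotopic if $\lambda\cdot[L]=0$, where $[L]$ is taken mod $2$. In that case the only twisting on $L$ is by shifts, according to the Maslov class. An object of rank one then always exists over $R_1$. Over $R$, one can exist only if the Maslov class is divisible by $N$.

\begin{lemma}\label{th:core}
For this datum, microsheaves of $R_1$-modules on the core with finite microstalks form a dg category equivalent to $\Cat^\lambda$. Over $R$, one obtains the objects with a length grading mod $N$. Extension of scalars forgets this grading.
\end{lemma}

\proof A local system on $S^{n-1}$ is a module $W$ with a closed endomorphism $y$ of degree $-N$. Near a double point, the core is the union of the zero-section and one fibre in $T^*\R^n$. Microsheaves there are sheaves on $\R^n$ which are locally constant away from the origin. Such a sheaf consists of $(W,y)$, a map $U\to W$, and a null-homotopy of the restriction of $y$ to $U$. Equivalently, it is a factorization $y=x'x$ through the cone $W'$ of $U\to W$. Its microlocalization along the fibre is, up to shift and the antipodal map, the cone of the map from the constant system $U$ to $(W,y)$. This is $(W',xx')$.

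A twisted local system on $Z_i$ minus its double points consists of a module $W_i$, one endomorphism $y_j$ for each puncture, and a homotopy $t_i$ from $\sum y_j$ to $\lambda_iu$. Gluing sets $y_j=x_{ij}x_{ji}$, which gives \eqref{eq:components}. Since our graph is a tree, we can shift the $W_i$ so that all $x_{ij}$ have degree $0$ mod $N$. We have obtained modules over the free dg algebra generated by $x$ and $t$. Its standard bimodule resolution, which has one generator for each $e_i$, $x_{ij}$ and $t_i$, identifies their morphism complexes with $\Hom_A(P,P')$. \qed

{\em References.} For $\lambda=0$, the corresponding computation of the wrapped Fukaya category is in \cite{karabas-lee}. Obstructing exact Lagrangians by a generic twist goes back to \cite{ritter}; compare also the generic K3 categories of \cite{hms}. For $n=2$, bulk deformations are related to $\Pi^\lambda$ in \cite{hong-lau-tan}.

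\section{Proof of Theorem \ref{th:main}}

Suppose first that the Maslov class vanishes, so that $L$ is orientable. Apply Proposition \ref{th:regular} to the trivial local system. Its generizations have rank one, so $H^j(L;k)=0$ for $1<j<n-1$. In characteristic two, this shows that $L$ is spin. We can then use every characteristic. It follows that $H_j(L;\Z)=0$ in the same range, and that $H_1(L;\Z)$ is torsion-free. Poincar\'e duality gives part \eqref{item:integral}.

Now assume that $H^1(L;\Z)=0$, and work in characteristic zero. The trivial local system $\mathbf 1$ has no deformations, so it is regular after a field extension. For a weight-graded object, let $\alpha(z)\in\Z[z^{\pm1}]^I$ be the Euler characteristic of the spaces $W_i$, with $z$ recording weight. The corresponding Euler characteristic of $\Ext^*$ is
\[
 \langle\alpha,\alpha'\rangle=\alpha'(z)^T\big(B+(-1)^nzB^T\big)\,\alpha(z^{-1}),
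\]
where $B$ is an integer matrix such that $B+B^T$ is the Cartan matrix. Let $\xi$ be regular of rank $r$, and put $h(\xi)=\dim H^1(L;\End\xi)$. Then, for suitable orientations,
\begin{equation}\label{eq:norm}
 \alpha_\xi(1)=r[L],\qquad\langle\alpha_\xi,\alpha_\xi\rangle=(1-h(\xi))\,(1+(-1)^nz).
\end{equation}
If a prime $p$ divides $\alpha_\xi(1)$, then $\langle\alpha_\xi,\alpha_\xi\rangle$ is divisible by $(1-z)^2$ mod $p$, so $p$ divides $1-h(\xi)$. Hence $h(\xi)=0$ implies that $r[L]$ is primitive. Taking $\xi=\mathbf 1$ proves part \eqref{item:class}.

Suppose that $L,L'$ are as in part \eqref{item:pair} and disjoint. The difference $\delta$ of their classes $\alpha$ satisfies $\langle\delta,\delta\rangle=2(1+(-1)^nz)$. Setting $z=(-1)^n$ gives $q(\delta((-1)^n))=2$. But this vector is divisible by $2$, so its value under $q$ is divisible by $4$. This contradiction proves part \eqref{item:pair}.

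For part \eqref{item:group}, note that $\pi_1(L)$ is perfect. If it has a nontrivial representation, it therefore has an irreducible one of rank $r\geq2$. By Proposition \ref{th:regular}, there is then a regular $\xi$ of that rank, and we have seen that $h(\xi)\geq1$. For even $n$, setting $z=1$ in \eqref{eq:norm} gives $1-h(\xi)=r^2$, a contradiction. For odd $n$ we need another step.

\begin{lemma}\label{th:pair}
Let $n$ be odd. Let $\zeta$ be regular of rank $r$, with $H^*(L;\zeta)$ concentrated in degrees $1$ and $n-1$. Put $e=\dim H^1(L;\zeta)$. Then $h(\zeta)=1+r^2+2re$.
\end{lemma}

\proof By duality and $\chi(L)=0$, the groups $H^1$ and $H^{n-1}$ of both $\zeta$ and $\zeta^\vee$ have dimension $e$. We claim that, after shifting the weights of $E(\zeta)$, both groups $H^1$ have weight zero. We may assume that $e>0$. Shift so that some nonzero $a\in H^1(L;\zeta)$ has weight zero, and let $0\to\zeta\to\sigma\to\mathbf 1\to0$ be the corresponding extension. Then $E(\sigma)$ is weight-graded. The local system $\End\sigma$ has one-dimensional $H^0$ and vanishing $H^2$. Its $H^1$ is filtered with quotients
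\[
 H^1(L;\zeta)/ka,\qquad H^1(L;\End\zeta),\qquad H^1(L;\zeta^\vee).
\]
So $\sigma$ has a universal deformation over a smooth formal base.

The generic fibre of this deformation is irreducible. Indeed, $\zeta$ is the only nonzero proper subsystem of $\sigma$. Since $\Hom(\zeta,\mathbf 1)=0$, the locus over which it deforms as a subsystem is a closed subscheme of the base. This subscheme is proper, because $H^1(L;\zeta^\vee)\neq0$. The generic fibre represents a generic point of the representation variety, so by Proposition \ref{th:regular} it is weight-graded after a field extension. Hence the vector field induced by $\gamma$ on the base vanishes identically. Its linear part is $\pm N$ times the weight operator on $H^1(L;\End\sigma)$, which proves the claim.

By duality both groups $H^{n-1}$ have weight one, so $\langle\alpha_{\mathbf 1},\alpha_\zeta\rangle=\langle\alpha_\zeta,\alpha_{\mathbf 1}\rangle=-e(1-z)$. For $\delta=\alpha_\zeta-r\alpha_{\mathbf 1}$ we find
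\[
 \langle\delta,\delta\rangle=(1-h(\zeta)+2re+r^2)(1-z).
\]
Since $\delta(1)=0$, the left side is divisible by $(1-z)^2$, and the lemma follows. \qed

Put $\nu(\xi)=(h(\xi)-1)/r^2\geq0$. The deformations of $\xi$ are unobstructed, so it has an irreducible generization $\xi'\not\iso\xi$. By semicontinuity, $\xi^\vee\otimes\xi'$ has no cohomology in degrees $2,\dots,n-2$, and $\dim H^0-\dim H^1$ is still $1-h(\xi)$. So its cohomology lies in degrees $1$ and $n-1$, with $\dim H^1=h(\xi)-1$. In characteristic zero, $\xi^\vee\otimes\xi'$ is semisimple. For one of its irreducible summands, the ratio of $\dim H^1$ to the rank is at least $\nu(\xi)$. A regular generization $\zeta$ of this summand has the same Betti numbers, because the degrees $1$ and $n-1$ are not adjacent. Lemma \ref{th:pair} gives
\[
 \nu(\zeta)\geq1+2\nu(\xi).
\]
Repeating the construction makes $\nu$ arbitrarily large. But $\nu$ is bounded by the number of generators of $\pi_1(L)$. This proves part \eqref{item:group}.

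It remains to prove part \eqref{item:mod2}, with no assumption on the Maslov class. Let $\operatorname{char}k=2$, and choose an admissible $\lambda$ with $\lambda\cdot[L]=0$. By Theorem \ref{th:ns} and Lemma \ref{th:core}, a rank one local system of $R_1$-modules gives an object $E$ of $\Cat^\lambda$. Its deformations correspond to deformations of that local system. These still have rank one, since a scalar of square zero in $\O$ vanishes. The endomorphisms of a rank one local system form the constant system. So every generization of $E$ has the cohomology of $L$ as its endomorphism ring, and in particular is indecomposable.

Choose a composite $\Psi$ of twists such that $\Psi E\iso(X,t)$ is reduced, and let $X'$ be the brick given by Proposition \ref{th:brick}. By Lemma \ref{th:minimal}\eqref{item:filtration},
\[
 2+\ext^1(X,X)\leq\dim H^*(L;k)=2+\ext^1(X',X').
\]
Since $X$ and $X'$ have the same dimension vector, \eqref{eq:euler} shows that $X$ is itself a brick. If $X$ is rigid, then $L$ is a $\Z/2$-homology sphere and we are done. Otherwise $\ext^1(X,X)\geq2$.

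We claim that $(X,0)$ also comes, under $\Psi\psi$, from a rank one local system. Take a nonzero class in $\Ext^1(X,X)$, represented by an endomorphism $a$ of length one. Its cone on $(X,t)$ is $(\tilde X,t\oplus t)$, where $\tilde X$ is a nonsplit self-extension of $X$. Endomorphisms of $\tilde X$ are triangular with equal scalar diagonal entries. Since $2\tr t=0$, Lemma \ref{th:minimal}\eqref{item:functional} identifies this cone with the cone of $a$ on $(X,0)$. Moreover $\tr(a^2)=0$, so $a^2$ is null-homotopic. Thus $(X,0)$ is a summand of the cone of $a^2$, which is an extension of two copies of the cone of $a$. So $(X,0)$ comes from a local system.

The cone of $a$ has rank two, as one sees from $(X,t)$. Hence every nonzero $a$ acts on the stalk belonging to $(X,0)$ with square zero and one-dimensional kernel. That stalk therefore has rank at most two. It cannot have rank two, because there is no two-dimensional space of nilpotent $2\times2$ matrices. This proves the claim.

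Finally, $\Psi^{-1}(X,0)$ is length-graded, so it has the form $G\otimes_RR_1$ for a microsheaf $G$ over $R$. Being a direct summand of this object over $R$, the microsheaf $G$ lies in the image of $\psi$. It comes from a twisted local system of rank one, so the Maslov class is divisible by $N$. Its endomorphisms are $H^*(L;k)$, graded mod $N$. They are also those of $(X,0)$, where everything apart from the identity and the top class has degree one. Hence $H^j(L;k)=0$ for $1<j<n-1$, which completes the proof.

{\em References.} The arguments for parts \eqref{item:class} and \eqref{item:pair} follow \cite{seidel12}.

\end{document}
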